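# The one-dimensional self-repelling Brownian polymer converges to the true self-repelling motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Durrett–Rogers Brownian polymer on the line, in its stationary environment, with a smooth, compactly supported, nonnegative interaction of positive type and arbitrary strength. We prove that its potential profiles converge to the full Brownian web of Fontes and Newman. We deduce that the polymer, rescaled by $t^{2/3}$, converges with all moments to the true self-repelling motion of Tóth and Werner. In particular $\mathbb E X_t^2\sim \mathrm{const}\cdot t^{4/3}$. The best previous bounds were $t^{5/4}$ and $t^{3/2}$.

## 1. Introduction

Throughout,

$$b\in C_c^\infty(\mathbb R),\qquad b\ge0,\qquad \hat b\ge 0,\qquad b\not\equiv0. \tag{1.1}$$

An example is any positive multiple of $\varphi*\varphi$, with $\varphi$ an even mollifier. The self-repelling Brownian polymer [NRW, DR] is

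$$dX_t=dB_t-U_t'(X_t)\,dt,\qquad U_t(y)=U_0(y)+\int_0^t b(y-X_s)\,ds. \tag{1.2}$$

Write $\omega_t=-U_t'$, and let $\pi$ be the law of the centred Gaussian field with covariance $b(x-y)$. Tarrès, Tóth and Valkó [TTV, Theorem 1] proved that $\pi$ is invariant and ergodic for the Markov process $\omega_t(X_t+\cdot)$. The *stationary polymer* has $X_0=0$, $U_0(0)=0$ and $\omega_0\sim\pi$ independent of $B$. It extends to all $t\in\mathbb R$.

### Previous results

Tóth and Werner conjectured that the polymer has a limit on the scale $t^{2/3}$; the expected limit is their true self-repelling motion [TW]. For the stationary polymer, [TTV, Conjecture 2] predicts $\mathbb EX_t^2\asymp t^{4/3}$. That paper proves

$$t^{5/4}\lesssim \mathbb EX_t^2\lesssim t^{3/2},$$

with the lower bound in the sense of Laplace transforms. Giles and Gräfner [GG] record these as the best known bounds and extend them to singular interactions.

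Limit theorems with exponent $2/3$ are known for special lattice walks. They are due to Tóth [T] and Tóth–Vető [TV], and, at the level of processes, to Newman–Ravishankar [NR] and Kosygina–Peterson [KP]. These proofs rest on an exact Ray–Knight property: the local time is Markov in the space variable. As noted in [GG], a smooth interaction destroys this property.

### The limit objects

The profiles $U_t$ increase with $t$, so they form a family of noncrossing bi-infinite paths. We regard this family as a stochastic flow whose "time" is $y$. Fontes and Newman constructed the *full Brownian web* (FBW), a random compact set of bi-infinite paths, and proved the following [FN, Theorems 3.1 and 4.1].

**(FN)** Through each fixed $z=(x,a)$ there is a.s. a unique FBW path $\Lambda^\infty_z$. Suppose that random compact sets of noncrossing paths contain paths whose forward parts converge in law to coalescing standard Brownian motions started from $\mathbb Q^2$. Then these sets converge in law to the FBW, in the Hausdorff topology of [FN].

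Put $T(z)=\int(\Lambda_z^\infty-\Lambda^\infty_{0,0})\,dy$. The *stationary true self-repelling motion* $\mathcal X$ has the following properties; see [TW, §10], [Du, §2.2] and [Ma, §2.3].

**(TW)** $\mathcal X$ is continuous and has continuous occupation densities. A.s., for every $z=(x,a)\in\mathbb Q^2$ with $T(z)\ge0$, we have $\mathcal X_{T(z)}=x$, and the occupation density at time $T(z)$ is $\Lambda^\infty_z-\Lambda^\infty_{0,0}$.

These times are therefore distinct. They are dense in $[0,\infty)$, because the region between the profiles at two different times contains a rational point.

### The result

**Theorem.** *Assume (1.1) and consider the stationary polymer.*

1. *If $\int b=1$, the closure of $\{h^{-1}U_t(h^2\,\cdot):t\in\mathbb R\}$ converges in law to the FBW as $h\to\infty$.*
2. *As $t\to\infty$, in $C([0,\infty))$,*
$$(t^{-2/3}X_{st})_{s\ge0}\ \Longrightarrow\ \Big(\int b\Big)^{1/3}(\mathcal X_s)_{s\ge0}.$$
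3. *All moments of $t^{-2/3}\sup_{s\le t}|X_s|$ are bounded for $t\ge1$. Hence all moments of $t^{-2/3}X_t$ converge, and*
$$t^{-4/3}\,\mathbb EX_t^2\ \longrightarrow\ \Big(\int b\Big)^{2/3}\,\mathbb E\mathcal X_1^2\in(0,\infty).$$

The result concerns the stationary environment, as in [TTV]. We do not treat $U_0\equiv0$ or interactions of infinite range.

The proof has two main new ingredients. The first is an energy estimate showing that distant parts of the flow are almost independent (Sections 3 and 4). It replaces the Ray–Knight property. The second shows that well-separated curves cannot move together (Section 5).

We use the Gaussian description of the generator from [TTV]. The iteration in Section 3 is modelled on energy proofs of Saint-Venant's principle, and the commutator in Section 5 on [CET]. Recovering the motion from curves and their merge points follows the idea of [NR, KP].

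**Conventions.** The process $\sigma^{-1}X_{\sigma^2t}$ is the stationary polymer with interaction $\sigma^2b(\sigma\,\cdot)$. So we assume $\int b=1$, and fix $r$ with $\operatorname{supp}b\subset[-r,r]$. Constants $C,\kappa>0$ may depend on $b$. The symbol $O(h^{-\infty})$ means $O(h^{-N})$ for every $N$.

## 2. The flow and the generator

### 2.1. A stationary flow

A state is $\eta=(X,U)$. Given an anchor $x_0$, we write it as $(X,u,\omega)$, with $u=U(x_0)$ and $\omega=-U'$. The measure

$$m=dX\,du\,\pi(d\omega)$$

does not depend on the anchor. It is invariant for (1.2), because $(X_t,U_t(X_t))$ is an additive functional of the stationary environment process. Let $\mathbb P_m$ be the associated measure on two-sided trajectories, and $\theta_t$ the time shift.

**Lemma 2.1.** *Almost every trajectory spends infinite time in every open interval, in both time directions.*

*Proof.* By ergodicity and reflection symmetry, $(X_t)_{t\ge0}$ is either a.s. bounded or a.s. unbounded on both sides. If it stays in $[-R,R]$, then

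$$t=\int(U_t-U_0)\le C_R\sup_{|y|\le 2R+r}\big(|\omega_t(X_t+y)|+|\omega_0(y)|\big).$$

The right side is tight in $t$, so this has probability zero. Hence $X$ visits every interval.

Also $X_t/t\to0$ by the ergodic theorem. Sums of a stationary ergodic integrable sequence of mean zero are recurrent [At]. Applied to the ergodic components of the time-one shift, this gives $\liminf_{n\to\pm\infty}|X_{s+n}-X_s|=0$ for a.e. $s$. Integrate over $s$ in a unit time interval during which $X$ visits the given interval. ∎

Thus $t\mapsto U_t(x)$ is continuous, nondecreasing and onto $\mathbb R$. Define

$$\tau(x,a)=\inf\{t:U_t(x)>a\},\qquad \Lambda_{x,a}=U_{\tau(x,a)}.$$

These curves are totally ordered.

Let $g(\eta)=b(X)1\{0\le U(0)\le1\}$, so that $\int g(\eta_t)\,dt=1$. Let $\mathbf P$ be the probability measure $g(\eta_0)\mathbb P_m$. By stationarity, for every path functional $G\ge0$,

$$\mathbf E\int_{\mathbb R} G\circ\theta_t\,dt=\mathbb E_mG. \tag{2.1}$$

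By (2.1), replacing $g$ with a translate does not change $\mathbf P$ on shift-invariant events. So the family $(\Lambda_{x,a})$ is invariant in law under translations of the plane and under $x\mapsto-x$.

Now take $G=g(\eta_0)G'$ in (2.1), with $G'$ invariant under vertical translations. Together with translation invariance this gives:

**(P)** Seen from time $\tau(x,a)$, the trajectory is the polymer started from $U(x)=a$, with $X\sim b(X-x)dX$ and $\omega\sim\pi$ independent.

In particular, $\Lambda_{x,a}-a$ is a centred Gaussian process whose derivative has law $\pi$, and

$$\mathbf E|\Lambda_{x,a}(y)-\Lambda_{x,a'}(y)|=|a-a'|. \tag{2.2}$$

The trajectory seen from $\tau(0,0)$ differs from the stationary polymer by a random translation of the plane, which disappears on rescaling. We may therefore prove parts 1 and 2 under $\mathbf P$.

### 2.2. The generator

We view $v\in L^2(m)$ as a function of $X$ with values in $\mathcal H=L^2(du\,d\pi)$. A prime denotes $\partial_X$. The inner products of $\mathcal H$ and $L^2(m)$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$, and their norms are $|\cdot|_{\mathcal H}$ and $\|\cdot\|$. Everything below also applies *without height*, meaning that the variable $u$ is omitted.

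Let $D_X$ be differentiation in $\omega$ in the direction $b_X=b(\cdot-X)$. This is the annihilation operator of the Gaussian variable $\omega(X)$, and $D_X+D_X^*=\omega(X)$; see [Ja].

Let $\mathcal C$ be the span of products of a $C_c^\infty$ function of $(X,u)$ and a polynomial in finitely many $\omega(y)$. By Itô's formula, $\mathcal C$ lies in the domain $\mathcal D$ of the $L^2(m)$ generator, and on $\mathcal C$

$$\mathcal Lv=\tfrac12v''+D_X^*v'+(D_Xv)'+b(X-x_0)\partial_uv.$$

Equivalently,

$$-\langle g,\mathcal Lv\rangle=\int\Big[\tfrac12(g',v')+(g',D_Xv)-(D_Xg,v')-b(X-x_0)(g,\partial_uv)\Big]dX. \tag{2.3}$$

**Lemma 2.2.** *$\mathcal C$ is a core for $\mathcal L$.*

*Proof.* Let $g\perp(1-\mathcal L)\mathcal C$. We must show that $g=0$, and we may first mollify $g$ in $u$. Its Wiener chaos components satisfy, as distributions,

$$g_n-\tfrac12g_n''+(D_Xg_{n+1})'+D_X^*g_{n-1}'+b(X-x_0)\partial_ug_n=0.$$

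On each chaos, $D_X$ and its $X$-derivative are uniformly bounded. So $g_n-\frac12g_n''$ is in $H^{-1}$ in the variable $X$, and $g_n\in H^1$. Pairing with $g_n$ gives

$$\|g_n\|^2+\tfrac12\|g_n'\|^2=\beta_n-\beta_{n-1},\qquad \beta_n=\operatorname{Re}\langle g_n',D_Xg_{n+1}\rangle,\quad\beta_{-1}=0.$$

Here $|\beta_n|\le C\sqrt{n+1}\,\|g_n'\|\|g_{n+1}\|$. Sum with weights $w_n=(1-n/N)_+^2$, using $w_n-w_{n+1}\le2\sqrt{w_n}/N$. This gives $\sum w_n\|g_n\|^2\le C\|g\|^2/N$. Let $N\to\infty$. ∎

Consequently, every $v\in\mathcal D$ satisfies

$$\tfrac12\|v'\|^2=-\operatorname{Re}\langle v,\mathcal Lv\rangle,\qquad dv(\eta_t)=\mathcal Lv(\eta_t)\,dt+v'(\eta_t)\,dB_t. \tag{2.4}$$

**Closure.** We shall use (2.3) for $v\in\mathcal D$ with $\mathcal Lv\in L^1(m)$. The test function $g$ will be bounded, and on a half-line it will equal a constant $g_\infty\in\mathcal H$ with $D_Xg_\infty=0$ there. The justification is always as follows.

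First take $v\in\mathcal C$, and multiply $g$ by a cutoff $\chi$ that falls linearly to zero over a length $R$ in that half-line. The extra term is

$$\int\chi'\big[\tfrac12(g_\infty,v')+(\omega(X)g_\infty,v)\big]dX=O\big(R^{-1/2}|g_\infty|_{\mathcal H}(\|v\|+\|v'\|)\big).$$

In each use, we put the other terms into a form that is continuous for $\|v\|+\|v'\|$. We then pass to $\mathcal D$ by Lemma 2.2, and let $R\to\infty$.

**Resolvents.** Let $q$ be a bounded complex function with $\operatorname{Re}q\ge q_0(X)\ge0$, where $q_0$ is bounded away from zero on some interval. For $f\in L^1\cap L^2$ and $\lambda>0$, set

$$v_\lambda=(\lambda+q-\mathcal L)^{-1}f=\mathbb E_\eta\int_0^\infty e^{-\lambda t-\int_0^tq(\eta_s)ds}f(\eta_t)\,dt. \tag{2.5}$$

By stationarity and Lemma 2.1, as $\lambda\to0$,

$$\lambda\|v_\lambda\|_{L^1}\le\mathbb E_m\Big[|f(\eta_0)|\int_0^\infty\lambda e^{-\lambda t-\int_{-t}^0q_0(X_s)ds}dt\Big]\longrightarrow0. \tag{2.6}$$

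## 3. Locality

Take the anchor $x_0=r$, or work without height. In (2.5), assume the following, with $H$ large.

- $q$ and $f$ are bounded, vanish for $X<0$, and depend only on $(X,u,\omega|_{[0,\infty)})$.
- $q_0$ is supported in $[0,H]$, and $\int q_0\ge1/H$.
- $v_\lambda\to v$ a.e. as $\lambda\to0$, and $|v_\lambda|$ is dominated by a fixed bounded element of $\mathcal H$.

Define the energy

$$\mathcal E(g)=\tfrac12\|g'\|^2+\int q_0(X)|g(X)|_{\mathcal H}^2\,dX.$$

By (2.4), $\mathcal E(v_\lambda)\le\|v_\lambda\|_\infty\|f\|_{L^1}$. So $v_\lambda'\to v'$ weakly, while $v_\lambda\to v$ in $L^2_{\rm loc}(\mathbb R;\mathcal H)$. Passing to the weak limit in (2.4) gives

$$dv(\eta_t)=(qv-f)(\eta_t)\,dt+v'(\eta_t)\,dB_t. \tag{3.1}$$

**Proposition 3.1.** *Let $2r\le d\le H$. There is a function $z$ of $(X,u,\omega|_{[-d,\infty)})$, constant in $X$ for $X\le-d$, such that*

$$\|(v-z)'\|^2+H^{-1}\sup_{|X|\le H}|v(X)-z(X)|_{\mathcal H}^2\le Ce^{-\kappa d/\sqrt H}\,\mathcal E(v).$$

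*The constants depend only on $b$.*

*Proof.* For $k\ge0$ put $x_k=-kr$ and $J_k=[x_{k+1},x_k]$; in this proof the anchor is written simply as $r$. Let $E_k$ be conditional expectation given $u$ and $\omega|_{[x_k,\infty)}$. Set

$$Q_k=E_{k+1}-E_k,\qquad (\Pi_kg)(X)=E_k\,g(X\vee x_{k+1}).$$

*Step 1: a flux identity.* For $X\ge x_k$, the operators $D_X$ and $E_k$ commute. For $X\le x_{k+1}$ we have $D_XE_k=0$. For $X\in J_k$, Gaussian integration by parts gives

$$K_Xg:=(E_kD_X-D_XE_k)g=E_k[\xi_Xg],\qquad \xi_X=\omega(X)-E_k\omega(X).$$

The variable $\xi_X$ is independent of $\omega|_{[x_k,\infty)}$ and is a function of $\omega|_{[x_{k+1},\infty)}$. Hence

$$|K_Xg|_{\mathcal H}\le\sqrt{b(0)}\,|Q_kg|_{\mathcal H}. \tag{3.2}$$

Use $\Pi_kg$ as the test function in (2.3). On taking real parts the $\partial_u$ term vanishes, and the two $D_X$ terms cancel outside $J_k$. So

$$-\operatorname{Re}\langle\Pi_kg,\mathcal Lg\rangle=\tfrac12\|(\Pi_kg)'\|^2+\operatorname{Re}\int_{J_k}(g',K_Xg)\,dX.$$

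By (3.2) and closure, this holds for $g=v_\lambda$. Subtract it from (2.4) and write $y=v_\lambda-\Pi_kv_\lambda$:

$$\tfrac12\|y'\|^2=\operatorname{Re}\langle y,f-qv_\lambda-\lambda v_\lambda\rangle+\operatorname{Re}\int_{J_k}(v_\lambda',K_Xv_\lambda)\,dX.$$

For $X\ge0$ we have $E_ky(X)=0$. Therefore $\langle y,f\rangle=0$ and $\langle y,qv_\lambda\rangle=\langle y,qy\rangle$. The $\lambda$ term tends to zero by (2.6).

Put $y_k=v-\Pi_kv$ and $\mathcal E_k=\mathcal E(y_k)$. Letting $\lambda\to0$, we obtain

$$\mathcal E_k\le C\int_{J_k}|v'|_{\mathcal H}\,|Q_kv|_{\mathcal H}\,dX. \tag{3.3}$$

*Step 2: iteration.* The sequence $\mathcal E_k$ is nonincreasing, and $\mathcal E_0\le\mathcal E(v)$. For any $g$ and $|X|\le H$, comparison of $g(X)$ with its values on the support of $q_0$ gives

$$|g(X)|^2_{\mathcal H}\le8H\,\mathcal E(g). \tag{3.4}$$

The $Q_k$ are mutually orthogonal projections, so $\sum_k\mathcal E(Q_kg)\le\mathcal E(g)$.

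For $k>j$ we have $v'=y_j'$ on $J_k$, and $Q_kv=Q_ky_j$. Sum (3.3) over $j<k\le j+n$. Apply Cauchy–Schwarz, and then (3.4) to each $Q_ky_j$. As long as $x_{j+n+1}\ge-H$, this gives

$$n\,\mathcal E_{j+n}\le C\|y_j'\|\Big(H\sum_k\mathcal E(Q_ky_j)\Big)^{1/2}\le C\sqrt H\,\mathcal E_j.$$

So the energy halves every $O(\sqrt H)$ steps. Take $z=\Pi_kv$ with $k=\lfloor d/r\rfloor-1$, and use (3.4). ∎

We also use translates and reflections of this proposition.

## 4. Distant parts of the flow are almost independent

For large $h$ put

$$H=h^{1.02},\qquad d=h^{0.6},\qquad \mathsf B=[-h^{2.01},h^{2.01}]\times[-h^{1.01},h^{1.01}].$$

A *right functional at $x$* is a variable $A=\int_{\mathbb R}p(\eta_t)\,dt$, where:

- $p$ is real, bounded and $m$-integrable;
- $p$ depends only on $(X,U|_{[x,\infty)})$;
- $p$ vanishes unless $X\ge x$ and the graph of $U$ meets $\mathsf B$.

Left functionals are defined by reflection.

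**Proposition 4.1.** *Uniformly over $|x|\le h^{2.01}$, left functionals $A_-$ at $x-d$, and right functionals $A_+$ at $x+d$,*

$$\mathbf Ee^{iA_-+iA_+}-\mathbf Ee^{iA_-}\,\mathbf Ee^{iA_+}=O(h^{-\infty}).$$

*Proof.* Translate so that $x=0$. We describe the construction on the right; the left is symmetric.

Use the height $u=U(d+r)$. The curve $\Lambda_{d+r,H}$ passes above the box except with probability $O(h^{-\infty})$. So we may multiply the integrand $p_+$ by $1\{u\le H\}$. Put

$$A_+(t)=\int_0^tp_+(\eta_s)\,ds,\qquad w_+(\eta)=\mathbb E_\eta e^{iA_+(\infty)}.$$

In (2.5) take

$$q_0=b(X-d-r)/H,\qquad q=q_0-ip_+,\qquad f=ie^{u/H}p_+.$$

Since $du_t=Hq_0(X_t)dt$, we get $v_\lambda=e^{u/H}\,\mathbb E_\eta[e^{iA_+(\mathsf e)}-1]$, where $\mathsf e$ is an independent exponential time of rate $\lambda$. Thus $|v_\lambda|\le2e^{u/H}1\{u\le H\}$, and the limit is $v=e^{u/H}(w_+-1)$.

By (3.1), the martingale $N^+_t=e^{iA_+(t)}w_+(\eta_t)$ satisfies

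$$dN_t^+=e^{iA_+(t)}w_+'(\eta_t)\,dB_t,\qquad |N_t^+|\le1.$$

Start the process at $\tau(d+r,a)$, with $a$ uniform in $[a_0-1,a_0]$. By (2.1), its expected occupation measure equals $m$ on $\{u>a_0\}$. Letting $a_0\to-\infty$ gives $\|w_+'\|\le1$. Hence $\mathcal E(v)\le C$, uniformly in $p_+$.

Apply Proposition 3.1 with base point $d$ and distance $d/2$. Since $d/\sqrt H=h^{0.09}$, we obtain two statements in $L^2(m)$ restricted to $\{u\ge-2H\}$:

(i) $w_+'1\{X\le0\}$ has norm $O(h^{-\infty})$.

(ii) On $\{|X|\le r\}$, $w_+$ is within $O(h^{-\infty})$ of a function of $U|_{[r,\infty)}$. We may take this function bounded by $1$.

Now start the process at $\tau(0,a)$, where $a$ is an independent Gaussian with mean $-H$ and variance $\int_0^rsb(s)\,ds$. With this variance, the Gaussian processes $U_0|_{[r,\infty)}$ and $U_0|_{(-\infty,-r]}$ have zero covariance, so they are independent. The initial law has bounded density with respect to $m$. By (2.1), the expected occupation measure is at most $m$.

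Let $\Omega_0$ be the event that $-2H<U_0(y)<-H/2$ for all $|y|\le2h^{2.01}$. It has probability $1-O(h^{-\infty})$. On $\Omega_0$ we have $A_\pm=A_\pm(\infty)$, and both heights stay above $-2H$. By (i), its reflection, and Cauchy–Schwarz,

$$\big|\mathbb E\,1_{\Omega_0}(N^+_\infty N^-_\infty-N_0^+N_0^-)\big|\le\mathbb E\,1_{\Omega_0}\int_0^\infty|w_+'w_-'|(\eta_t)\,dt=O(h^{-\infty}).$$

By (ii) and independence, $\mathbb EN_0^+N_0^-=\mathbb EN_0^+\,\mathbb EN_0^-+O(h^{-\infty})$. ∎

Call a variable *regular* if it is a function of a bounded number of curve values $\Lambda_{x,a}(y)$, with supremum and Lipschitz constant at most a fixed power of $h$. We require $(x,a)$ to be in the interior of $\mathsf B$, and $|y|\le h^{2.01}$. The numbers $x,y$ that occur are its *positions*. Polynomial expressions in curve values may be treated as regular, since truncating the values at $\pm H$ costs $O(h^{-\infty})$.

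**Corollary 4.2.** *Let $G_-$ be regular with all positions at most $x$. Let $G_+$ be either regular with all positions at least $x+3d$, or equal to $1\{A_+\ne0\}$ for a right functional at $x+3d$. Then $\operatorname{Cov}(G_-,G_+)=O(h^{-\infty})$, uniformly.*

*Proof.* By (2.2), $\Lambda_{x,a}(y)$ is the limit in probability, as $\varepsilon\to0$, of

$$\frac1\varepsilon\int b(X_t-x)\,1\{a\le U_t(x)\le a+\varepsilon\}\,U_t(y)\,1\{|U_t(y)|\le1/\varepsilon\}\,dt.$$

So Proposition 4.1 applies to arbitrary linear combinations of the curve values on each side.

Cut off the function defining a regular variable outside a cube of side $O(H)$, and mollify it at scale $h^{-N}$. For large $N$ the error is smaller than any prescribed power of $h$. The Fourier transform of the result has $L^1$ norm polynomial in $h$, so Fourier inversion proves the first case.

For the second case, use in addition $1\{A_+=0\}=\lim_{R\to\infty}R^{-1}\int_0^Re^{i\theta A_+}d\theta$. ∎

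## 5. Decorrelation in height

For large $\ell$ define

$$F=\ell^{-1/2}\big(U(\ell)-U(r)\big),\qquad F_a=F(\Lambda_{0,a}),\qquad c(a)=\mathbf E[F_0F_a].$$

The function $c$ is even and positive definite, and $1-C/\ell\le c(0)\le1$.

**Proposition 5.1.** *With constants independent of $\ell$:*

(a) $|c(a)-c(a')|\le C(|a-a'|/\sqrt\ell)^{1/4}$.

(b) $\int c(a)^2\,da\le C\ell$.

(c) $c(a)\le1-\kappa$ *whenever* $|a|\ge C\ell$.

Part (b) gives decorrelation at most large separations. Part (c) will prevent two curves from lingering at the exceptional ones.

*Proof of (a).* By (2.2), $\mathbf E|F_a-F_{a'}|\le2|a-a'|/\sqrt\ell$. The third moments are bounded. Interpolate to $L^2$ and apply Cauchy–Schwarz. ∎

For (b) and (c) we work without height. Let $\nu=b(X)dX\,d\pi$. Let $P_a$ be the semigroup of the polymer run with the clock $\int b(X_s)ds$. By (P), it preserves $\nu$, and $c(a)=\langle F,P_aF\rangle_\nu$ for $a\ge0$.

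For $\zeta=\alpha+i\beta$ with $\alpha>0$, solve

$$(\lambda+\zeta b-\mathcal L)v_\lambda=bF. \tag{5.1}$$

As $\lambda\to0$, $v_\lambda\to v=\int_0^\infty e^{-\zeta a}P_aF\,da$ in $L^2(\nu)$. Put $\hat c=\langle F,v\rangle_\nu$, the Laplace transform of $c$. By (2.4),

$$\lambda\|v_\lambda\|^2+\tfrac12\|v_\lambda'\|^2\ \longrightarrow\ e(\zeta):=\operatorname{Re}\hat c-\alpha\|v\|_\nu^2.$$

Fourier inversion and Plancherel's theorem give

$$\int\|v\|_\nu^2\,d\beta\le\frac\pi\alpha,\qquad
\frac1\pi\int e\,d\beta=\delta:=\int_0^\infty2\alpha e^{-2\alpha a}\big(\|F\|_\nu^2-\|P_aF\|_\nu^2\big)da\le1. \tag{5.2}$$

*Proof of (b).* Test (5.1) with the deterministic function $\phi(X)=\ell^{-1/2}(X\wedge\ell-r)_+$. It vanishes on the support of $b$. By (2.3) and (2.6),

$$\int\phi'(X)\,\mathbb E_\pi\big[\tfrac12v_\lambda'(X)+\omega(X)v_\lambda(X)\big]dX\to0.$$

Since $F=-\int\phi'\omega$, it follows that

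$$\mathbb E_\pi[Fv_\lambda(r)]=\int_r^\ell\mathbb E_\pi\Big[\Big(\tfrac12\phi'(s)+\int_s^\ell\phi'\omega\Big)v_\lambda'(s)\Big]ds+o(1).$$

The inner bracket is bounded in $L^2(\pi)$. Also $|v_\lambda(X)-v_\lambda(r)|_{\mathcal H}\le C\|v_\lambda'\|$ for $|X|\le r$. Hence $|\hat c|^2\le C\ell e$. Integrate in $\beta$, use (5.2), and let $\alpha\to0$. ∎

*Proof of (c).* Fix $\alpha=1/\ell$. It suffices to bound $\delta$ below. Indeed, $\|P_aF\|_\nu$ decreases in $a$, so

$$c(a)^2\le\|P_aF\|_\nu^2\le1-\delta+e^{-2a/\ell}.$$

*Step 1: a smoothing operator.* Since $b$ is a probability density, $1-\hat b(p)\ge\kappa\min(p^2,1)$. Let $\omega^\sharp$ be an independent Gaussian field with spectral density $1-\hat b$. Then $W=\omega+\omega^\sharp$ is a white noise. Moreover $\omega=b*W+\omega^\perp$, where $\omega^\perp$ is independent of $W$ and has spectral density $\hat b(1-\hat b)$.

Let $S$ map a function of $\omega$ to its conditional expectation given $W$. Its adjoint $S^*$ is conditional expectation given $\omega$. Put $\Gamma=S^*S$. We use $(\cdot,\cdot)$ and $|\cdot|_{\mathcal H}$ for functions of $W$ as well.

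Let $\nabla_k=\int k(x)\nabla_x\,dx$ denote differentiation in $W$ in the direction $k$. The two decompositions give

$$SD_X=\nabla_XS,\qquad D_XS^*=S^*\nabla_{b_X},\qquad D_Y\Gamma=\Gamma\bar D_Y,$$

where $\bar D_Y=\int b(X-Y)D_X\,dX$.

Differentiating in a fixed direction and then averaging over a Gaussian field is an operator on $L^2$. By integration by parts, its norm is at most the Cameron–Martin norm of the direction. Apply this to $\omega^\perp$ and to $\omega^\sharp$:

$$\|S(D_X-D_{X'})\|_{\rm op}^2\le C\int\frac{\hat b\,|e^{ipX}-e^{ipX'}|^2}{1-\hat b}\,dp\le C\qquad(|X-X'|\le2r), \tag{5.3}$$

$$\|S^*\nabla_{b_X-b_{X-r}}\|_{\rm op}^2\le C\int\frac{\hat b^2\,|1-e^{ipr}|^2}{1-\hat b}\,dp\le C. \tag{5.4}$$

*Step 2: a commutator bound.* Let $Mg=\Gamma(b*g)$, with convolution in $X$. By (2.3), for $g\in\mathcal C$,

$$-\operatorname{Re}\langle Mg,\mathcal Lg\rangle=\tfrac12\langle Mg',g'\rangle+\operatorname{Re}\iint b(X-Y)\big(g'(Y),\Gamma(D_X-\bar D_Y)g(X)\big)dX\,dY.$$

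By the definition of $\bar D_Y$, we may replace $g(X)$ with $g(X)-g(Y)$. Then (5.3) gives

$$|\operatorname{Re}\langle Mg,\mathcal Lg\rangle|\le C\|g'\|^2.$$

This extends to $\mathcal D$ by Lemma 2.2.

Pair (5.1) with $Mv_\lambda$. We have $\|Mg-\Gamma g\|_\nu\le C\|g'\|$. Also $\|\Gamma F-F\|_\nu\le C\ell^{-1/2}$, because $\Gamma\omega=b*\omega$. Letting $\lambda\to0$ yields

$$\operatorname{Re}\hat c\le Ce+C(1+|\zeta|\|v\|_\nu)\sqrt e+C\ell^{-1/2}\|v\|_\nu+\alpha\langle\Gamma v,v\rangle_\nu. \tag{5.5}$$

*Step 3: a Poincaré inequality for the smoothed solution.* We claim that

$$\langle\Gamma v,v\rangle_\nu\le C\big(\ell e+|\zeta|^2\|v\|_\nu^2+1\big). \tag{5.6}$$

Put $\bar v=\int b(X)v(X)\,dX$. It has mean zero, and $\|v-\bar v\|_\nu\le C\sqrt e$. So it suffices to bound the variance of $S\bar v$.

Let $\mathsf E_I$ be conditional expectation given $W|_I$. The two halves of $W$ are independent, so

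$$|S\bar v|_{\mathcal H}\le|(1-\mathsf E_{[0,\infty)})S\bar v|_{\mathcal H}+|(1-\mathsf E_{(-\infty,0]})S\bar v|_{\mathcal H}. \tag{5.7}$$

Apply Proposition 3.1 at the base point $-r$, and its reflection at the base point $\ell$. Use $q=\zeta b$, $q_0=\alpha b$, parameter $H=2\ell$ and distance $\ell/2$. To have a bounded source, first truncate $F$ at $\pm\ell$; this changes $\bar v$ by $O(\ell^{-\infty})$. Since $S$ enlarges the range of dependence by at most $r$, we get, uniformly in $\beta$,

$$|(1-\mathsf E_{[-2\ell,2\ell]})S\bar v|_{\mathcal H}=O(\ell^{-\infty}). \tag{5.8}$$

Let $(g_x)_{-2\ell\le x\le0}$ be a step process with $\int|g_x|_{\mathcal H}^2dx=1$, extended by zero. Assume that its value on each step is a smooth cylinder function of $W$ to the right of that step, bounded together with its derivatives. Let $I(g)$ be its backward Itô integral, so that

$$(I(g),\Psi)=\int(g_x,\nabla_x\Psi)\,dx.$$

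Such integrals are dense in the unit sphere of the range of $\mathsf E_{[-2\ell,\infty)}-\mathsf E_{[0,\infty)}$.

Put $\phi(X)=\int_X^\infty g_x\,dx$. For $w\in\mathcal C$, (2.3) gives

$$\langle S^*\phi,\mathcal Lw\rangle=\int\Big[\tfrac12(g_X,Sw')+(g_X,\nabla_XSw(X))+(S^*\nabla_{b_X}\phi(X),w')\Big]dX.$$

The first term is at most $\|w'\|$ in absolute value.

For the third term, adaptedness gives $\nabla_{b_X}g_x=0$ when $x\ge X+r$. It also gives $\nabla_{b_X}g_x=\nabla_{b_X-b_{X-r}}g_x$ when $x\ge X$. By (5.4),

$$|S^*\nabla_{b_X}\phi(X)|_{\mathcal H}\le C\int_X^{X+r}|g_x|_{\mathcal H}\,dx.$$

So the third term is at most $C\|w'\|$.

The second term equals

$$(I(g),Sw(0))-\int_{-2\ell}^0\big(I(g1_{(-\infty,s]}),Sw'(s)\big)ds.$$

Altogether,

$$|(I(g),Sw(0))|\le C\sqrt\ell\,\|w'\|+|\langle S^*\phi,\mathcal Lw\rangle|.$$

By closure we may take $w=v_\lambda$. On the support of $b$ we have $|\phi(X)|_{\mathcal H}\le\sqrt r$. So (5.1) and (2.6) give

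$$|(I(g),S\bar v)|\le C\big(\sqrt{\ell e}+|\zeta|\|v\|_\nu+1\big).$$

With (5.8), this bounds the first term in (5.7). The reflected argument bounds the second. This proves (5.6).

*Step 4: integration over low frequencies.* The measure $\pi^{-1}\operatorname{Re}\hat c\,d\beta$ is the spectral measure of $e^{-\alpha|a|}c(a)$. Use (a) and the truncation inequality for characteristic functions. They give a fixed $K$ such that, for all large $\ell$, this measure has mass at least $1/2$ on $\{|\beta|\le K\ell^{-1/2}\}$.

Insert (5.6) into (5.5) and integrate over this set. By (5.2) and Cauchy–Schwarz,

$$\frac\pi2\le C\delta+CK\sqrt\delta+O_K(\ell^{-1/4}).$$

Hence $\delta$ is bounded below. ∎

## 6. Convergence to the full Brownian web

Keep $d=h^{0.6}$, and put

$$\rho=h^{0.35},\qquad \ell=h^{0.8}.$$

Thus $\sqrt d\ll\rho\ll\sqrt\ell$ and $\ell\ll h$. Let $c$ be the function of Section 5 for this $\ell$.

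Fix finitely many points $(x_i,a_i)$, and put $\Lambda_i=\Lambda_{h^2x_i,ha_i}$. For a pair $i,j$, let $Z=\Lambda_j-\Lambda_i$. Let $X^*_{ij}$ be the maximum of $X$ between the two times that define these curves. Define also

$$\mathsf R(k)=r\vee\sup\{X_t:0\le U_t(0)\le k\},\qquad p(k,R)=\mathbf P(\mathsf R(k)>R).$$

The variable $\mathsf R(k)$ is finite and nondecreasing in $k$.

**Lemma 6.1 (restart).** *Let $h^2(x_i\vee x_j)\le x\le y=O(h^2)$. Let $G$ be regular with all positions at most $x$. Then, uniformly,*

$$|\mathbf E[G(\Lambda_i(y)-\Lambda_i(x))]|\le C\rho\,\mathbf E|G|+O(h^{-\infty}). \tag{6.1}$$

*If $|G|\le1$, then*

$$\mathbf E[G(Z(x+\ell)-Z(x))^2]=2\ell\,\mathbf E[G(1-c(Z(x)))]+o(\ell). \tag{6.2}$$

*If $0\le G\le1$, then uniformly in $R\ge0$,*

$$\mathbf E[G;\,X^*_{ij}>x+3d+R]\le\mathbf E[G\,p(|Z(x)|+6\rho,R)]+O(h^{-\infty}). \tag{6.3}$$

*Proof.* Put $x'=x+3d$. Let $(\chi_a)_{a\in\rho\mathbb Z}$ be the piecewise linear partition of unity with $\chi_a$ supported in $[a-\rho,a+\rho]$. Insert $\sum_a\chi_a(\Lambda_i(x))$ into the expectation. For (6.2) and (6.3), also insert $\sum_{a'}\chi_{a'}(\Lambda_j(x))$. Indices larger than $h^{1.005}$ in absolute value contribute $O(h^{-\infty})$.

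Outside an event of probability $O(h^{-\infty})$, both curves oscillate by less than $\rho$ on $[x,x']$. This settles (6.1) for $y\le x'$. It also shows that, where $\chi_a(\Lambda_i(x))>0$,

$$|\Lambda_i(y)-\Lambda_{x',a}(y)|\le V_a(y):=\Lambda_{x',a+2\rho}(y)-\Lambda_{x',a-2\rho}(y).$$

Corollary 4.2 factorizes each expectation into a part to the left of $x$ and a part to the right of $x'$. Since $\mathbf E\Lambda_{x',a}(y)=a$ and $\mathbf EV_a(y)=4\rho$, we obtain (6.1).

For (6.2), interpolation between the first and third moments gives

$$\mathbf EV_a(x+\ell)^2\le C\rho^{1/2}\ell^{3/4}=o(\ell).$$

Increments over intervals of length $O(d)$ are also negligible. So, with total error $o(\ell)$, we may replace the increment of $\Lambda_i$ by $\Lambda_{x',a}(x'+\ell)-\Lambda_{x',a}(x'+r)$, and likewise for $\Lambda_j$. The difference of these two variables has second moment $2\ell(c(0)-c(a-a'))$. Since $|a'-a-Z(x)|\le2\rho$, Proposition 5.1(a) gives (6.2).

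For (6.3) we may assume $R\ge r$. Between the two defining times, $U_t(x')$ lies in

$$J=[a\wedge a'-2\rho,\ a\vee a'+2\rho],\qquad |J|\le|Z(x)|+6\rho.$$

The height at $x'$ is constant while $X\ge x'+r$. So the polymer exceeds $x'+R$ while $U_t(x')\in J$ if and only if

$$\int1\{x'+R<X_t<x'+R+1,\ U_t(x')\in J\}\,dt\ne0.$$

This integral is a right functional, and the event has probability $p(|J|,R)$. Apply Corollary 4.2. ∎

**Proof of part 1 of the Theorem.** By (P), each $h^{-1}\Lambda_i(h^2\,\cdot)$ converges in law to Brownian motion, and its values have bounded moments. Let $(\gamma_i)$ be a subsequential joint limit of the forward parts.

By (6.1), each $\gamma_i$ is a martingale in the joint filtration. The curves are ordered, so $\gamma_j-\gamma_i$ never changes sign. Being a continuous martingale, it stays at zero once it gets there. It remains to show that $\gamma_i$ and $\gamma_j$ have zero covariation before they meet.

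Fix $t>s\ge x_i\vee x_j$. Put

$$n=\lfloor(t-s)h^2/\ell\rfloor,\qquad Z_k=Z(h^2s+k\ell),\qquad \Delta_k=Z_{k+1}-Z_k.$$

Let $G$ be regular, with $|G|\le1$ and positions at most $h^2s$. Summation by parts gives

$$\sum_{k<n}\psi'(Z_k)\Delta_k=\psi'(Z_0)(Z_n-Z_0)+\sum_{0<k<n}\big(\psi'(Z_k)-\psi'(Z_{k-1})\big)(Z_n-Z_k).$$

Apply (6.1) to each term, and note that $n\rho\sqrt\ell=o(h^2)$. If $\psi'$ and $\psi''$ are bounded by powers of $h$, then

$$\Big|\mathbf E\,G\sum_{k<n}\psi'(Z_k)\Delta_k\Big|\le C\rho\|\psi'\|_\infty+o(h^2)\|\psi''\|_\infty+O(h^{-\infty}). \tag{6.4}$$

*Exceptional separations are rarely visited.* Fix $\varepsilon>0$, and let

$$\mathcal N=\{a:|a|\ge\varepsilon h,\ |c(a)|>\varepsilon\}.$$

By Proposition 5.1(a) and (b), a $\sqrt\ell$-separated subset of $\mathcal N$ has at most $C_\varepsilon\sqrt\ell$ points. So the $h^{0.01}\sqrt\ell$-neighbourhood $\mathcal N^+$ of $\mathcal N$ has measure $o(h)$.

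Choose a convex $\psi$ with $\psi''=1_{\mathcal N^+}$ and $\|\psi'\|_\infty=o(h)$. Let $\chi(a)=(1-\operatorname{dist}(a,\mathcal N))_+$. Except with probability $O(h^{-\infty})$, every $|\Delta_k|$ is less than $h^{0.01}\sqrt\ell-1$. In that case

$$\psi(Z_{k+1})-\psi(Z_k)-\psi'(Z_k)\Delta_k\ge\tfrac12\chi(Z_k)\Delta_k^2.$$

Sum over $k$ and take expectations. The left side is $o(h^2)$, by (6.4) and $\mathbf E|Z_n-Z_0|\le Ch$. On the right side use (6.2) and Proposition 5.1(c). We get

$$\ell\sum_{k<n}\mathbf P(Z_k\in\mathcal N)=o(h^2). \tag{6.5}$$

*Identification of the limit.* Let $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$, and Taylor expand $\psi=\phi(\cdot/h)$ along $(Z_k)$. The first-order terms contribute $o(1)$ by (6.4). The third-order terms contribute $O(\sqrt\ell/h)$. By (6.2),

$$\mathbf E\,G\big[\phi(Z_n/h)-\phi(Z_0/h)\big]=\frac\ell{h^2}\sum_{k<n}\mathbf E\big[G\,\phi''(Z_k/h)(1-c(Z_k))\big]+o(1).$$

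Since $\varepsilon$ in (6.5) is arbitrary, the terms containing $c$ vanish in the limit. Thus $\phi(\gamma_j-\gamma_i)-\int\phi''(\gamma_j-\gamma_i)\,dy$ is a martingale.

So $\gamma_j-\gamma_i$ has quadratic variation of rate $2$ away from zero. Therefore $\gamma_i$ and $\gamma_j$ have zero covariation until they meet. By Lévy's characterization, the $\gamma_i$ are coalescing Brownian motions.

Finally, $U_t$ is continuous in $t$ and tends locally uniformly to $\pm\infty$ as $t\to\pm\infty$. So the profiles, together with the two infinite paths, form a compact noncrossing set. Now (FN) proves part 1. ∎

## 7. Convergence of the polymer

Part 1 does not exclude long, fast excursions that leave a very thin trace. The next lemma does.

**Lemma 7.1.** $\displaystyle\lim_{N\to\infty}\limsup_{k\to\infty}p(k,Nk^2)=0$.

*Proof.* Take $h=k$ and $Z=\Lambda_{0,k}-\Lambda_{0,0}$. Put $k'=Z(Kk^2)+6k^{0.35}$. By part 1 and (2.2), we can fix $K$ so that

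$$\mathbf E\sqrt{k'}\le\sqrt k/8$$

for all large $k$. In particular $\mathbf P(k'\le k/2)\ge3/4$.

For $\mu>0$ let $s(k)=\mathbf E[1-e^{-\mu\mathsf R(k)}]$. Integrate (6.3) in $R$. For every sufficiently large $k_0$, independent of $\mu$, and all $k>k_0$,

$$s(k)\le\mathbf Es(k')+(2K\mu)^{1/4}\sqrt k+1/k.$$

Here we used $1\wedge2K\mu k^2\le(2K\mu)^{1/4}\sqrt k$.

Let $g(k)=(4/k_0-2/k)1\{k>k_0\}$. If $k>k_0$ and $k'\le k/2$, then $g(k')\le4/k_0-4/k$. Hence $\mathbf Eg(k')\le g(k)-1/k$. It follows that

$$\big(s(k)-s(k_0)-2(2K\mu)^{1/4}\sqrt k-g(k)\big)_+$$

is subharmonic on $(k_0,\infty)$ for the Markov kernel $k\mapsto k'$. It is bounded and vanishes on $(0,k_0]$. The corresponding chain reaches $(0,k_0]$ a.s., because $\mathbf E\sqrt{k'}\le\sqrt k/8$. So this function is identically zero.

Take $\mu=1/(Nk^2)$ and let $k\to\infty$. Then $s(k_0)\to0$, so

$$\limsup_{k\to\infty}p(k,Nk^2)\le C(N^{-1/4}+1/k_0).$$

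Let $k_0\to\infty$. ∎

**Proof of part 2 of the Theorem.** For $z=(x,a)\in\mathbb Q^2$ put

$$\Lambda^h_z=h^{-1}\Lambda_{h^2x,ha}(h^2\,\cdot),\qquad T^h(z)=h^{-3}\big(\tau(h^2x,ha)-\tau(0,0)\big).$$

Let $X^h_t=h^{-2}X_{\tau(0,0)+h^3t}$. By (1.2),

$$T^h(z)=\int(\Lambda^h_z-\Lambda^h_{0,0})\,dy.$$

By part 1 and the uniqueness in (FN), the two-sided curves $\Lambda_z^h$ converge jointly to $\Lambda^\infty_z$. Along any sequence $h\to\infty$, choose a coupling in which this convergence is a.s. locally uniform.

For $z=(x,a)$ and $z'=(x',a')$, let $[m_-,m_+]$ be the smallest closed interval containing $x$, $x'$ and $\{\Lambda^\infty_z\ne\Lambda^\infty_{z'}\}$. It is bounded, since the limit curves coalesce in both directions. We claim that for each $\delta>0$,

$$\mathbf P\big(X^h\text{ stays in }[m_--\delta,m_++\delta]\text{ between }T^h(z)\text{ and }T^h(z')\big)\to1. \tag{7.1}$$

Fix $y>x\vee x'$. Apply (6.3) at $h^2y$, with $G$ a Lipschitz cutoff equal to $1$ when $|Z(h^2y)|\le\varepsilon h$ and to $0$ when $|Z(h^2y)|\ge2\varepsilon h$. Consider the event that $m_+<y$ while $X^h$ exceeds $y+\delta$ between the two times. Its probability is at most

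$$p(3\varepsilon h,\delta h^2/2)+o(1).$$

By Lemma 7.1, this vanishes as $h\to\infty$ and then $\varepsilon\to0$. A finite grid of values of $y$, together with reflection, gives (7.1).

By (7.1), the supports of $\Lambda_z^h-\Lambda^h_{0,0}$ are tight. Hence $T^h(z)\to T(z)$ in probability.

Fix $t_1$ and $\delta$. By (TW), there is a finite set of rational points, including $(0,0)$, with the following property. With probability at least $1-\delta$, their times $T(z)$ include a partition of an interval $[0,t_2]$ with $t_2>t_1$, and $\mathcal X$ oscillates by less than $\delta$ on each piece.

For consecutive points of this partition, (TW) shows that $[m_-,m_+]$ lies in the range of $\mathcal X$ on that piece. So (7.1) and the convergence of the times give

$$\liminf_{h\to\infty}\mathbf P\Big(\sup_{t\le t_1}|X^h_t-\mathcal X_t|\le4\delta\Big)\ge1-\delta.$$

This proves part 2 when $\int b=1$. The scaling in Section 1 gives the factor $(\int b)^{1/3}$ in general. ∎

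## 8. Moments

**Proof of part 3 of the Theorem.** Work without height, and let $X_0$ be uniform on $[0,1]$, independent of $\omega_0\sim\pi$. The law of $X-X_0$ is unchanged, and the law of each $\eta_s$ is at most $m$.

Let $t$ be large and $L=t^{2/3}$. For $j\ge0$ put $I_j=[(4j+2)L,(4j+3)L]$, and

$$\Theta_j=\exp\big(-t^{-1}\cdot\text{time spent in }I_j\text{ before reaching }[(4j+3)L,\infty)\big).$$

Let $w_j(\eta)=\mathbb E_\eta\Theta_j$. Apply Proposition 3.1 at the left end of $I_j$, with $H=4L$, distance $L$, and

$$f=q_0=t^{-1}1_{I_j},\qquad q=q_0+\mu1\{X\ge(4j+3)L\}.$$

Here $0\le v\le1$ and $\mathcal E(v)\le1$. As $\mu\to\infty$, $v\to1-w_j$. We obtain functions $z_j$ of $\omega|_{[(4j+1)L,\infty)}$, which are translates of one another, such that

$$\int_{|X-4jL|\le L}|w_j(X)-z_j|_{\mathcal H}\,dX=O(t^{-\infty}). \tag{8.1}$$

Their common mean is $\bar p=\mathbb E\Theta_0+o(1)$.

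The process $\mathcal X$ is continuous and unbounded above, so it spends positive time in $(2,3)$ before reaching $3$. This time is a lower semicontinuous functional of the path. By part 2, $\bar p\le1-\kappa$ for all large $t$.

Let $\sigma_0=0$, and for $j\ge1$ let $\sigma_j$ be the hitting time of $4jL$. Put $G_j=\prod_{i<j}\Theta_i$.

By stationarity and Gaussian moment bounds on the drift, $X$ moves by less than $L/2$ in every unit time interval in $[0,t+1]$, except with probability $O(t^{-\infty})$. Apply the strong Markov property at $\sigma_j+s$ and average over $s\in[0,1]$. Then use (8.1) and the domination by $m$ to replace $w_j$ with $z_j$. The environment on which $z_j$ depends has not yet changed at these times. Therefore, uniformly in $j$,

$$\mathbb E[G_{j+1};\sigma_{j+1}\le t]\le\mathbb E[G_j\,z_j(\omega_0);\sigma_j\le t]+O(t^{-\infty}).$$

The path up to $\sigma_j$ depends only on $X_0$, $B$ and $\omega_0|_{(-\infty,4jL]}$. So it is independent of $z_j(\omega_0)$, and the expectation on the right equals $\bar p\,\mathbb E[G_j;\sigma_j\le t]$.

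On $\{\sigma_n\le t\}$ we have $G_n\ge e^{-1}$. Iteration and reflection give

$$\mathbb P\Big(\sup_{s\le t}|X_s-X_0|>4nL\Big)\le C(1-\kappa)^n+O(t^{-\infty}),$$

uniformly in $n\ge1$.

Use this bound for $n\le t$. Beyond that range, use Cauchy–Schwarz and the bound $\|\sup_{s\le t}|X_s|\|_{L^p}\le C_pt$, which follows from stationarity of the drift. All moments of $L^{-1}\sup_{s\le t}|X_s|$ are therefore bounded. Convergence of moments follows from part 2. Finally $\mathbb E\mathcal X_1^2>0$, because $\mathcal X$ is self-similar and not identically zero. ∎

## References

[At] G. Atkinson, Recurrence of co-cycles and random walks, *J. London Math. Soc.* 13 (1976).

[CET] P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).

[Du] L. Dumaz, Large deviations and path properties of the true self-repelling motion, arXiv:1105.2948.

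[DR] R. Durrett, L. C. G. Rogers, Asymptotic behavior of Brownian polymers, *Probab. Theory Related Fields* 92 (1992).

[FN] L. R. G. Fontes, C. M. Newman, The full Brownian web as scaling limit of stochastic flows, *Stoch. Dyn.* 6 (2006).

[GG] H. Giles, L. Gräfner, Construction of the 1d self-repelling Brownian polymer, arXiv:2509.05286.

[Ja] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[KP] E. Kosygina, J. Peterson, Convergence of rescaled "true" self-avoiding walks to the Tóth–Werner "true" self-repelling motion, arXiv:2502.10960.

[Ma] L. Marêché, True self-repelling motion above a general barrier, arXiv:2602.21775.

[NR] C. M. Newman, K. Ravishankar, Convergence of the Tóth lattice filling curve to the Tóth–Werner plane filling curve, *ALEA* 1 (2006).

[NRW] J. Norris, L. C. G. Rogers, D. Williams, Self-avoiding random walk: a Brownian motion model with local time drift, *Probab. Theory Related Fields* 74 (1987).

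[TTV] P. Tarrès, B. Tóth, B. Valkó, Diffusivity bounds for 1D Brownian polymers, *Ann. Probab.* 40 (2012).

[T] B. Tóth, The "true" self-avoiding walk with bond repulsion on $\mathbb Z$: limit theorems, *Ann. Probab.* 23 (1995).

[TV] B. Tóth, B. Vető, Continuous time "true" self-avoiding random walk on $\mathbb Z$, *ALEA* 8 (2011).

[TW] B. Tóth, W. Werner, The true self-repelling motion, *Probab. Theory Related Fields* 111 (1998).
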